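\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{fact}{Fact}[section]
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Con}{\mathsf{Con}}
\newcommand{\Rec}{\mathsf{Rec}}
\newcommand{\Adv}{\mathsf{Adv}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}

\title{The Mod-2/Mod-3 Weak PRF Is Secure under LPN}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Boneh, Ishai, Passel\`egue, Sahai and Wu (TCC 2018) conjectured that the following ``dark matter'' function is a weak pseudorandom function (PRF): multiply the input by a secret random $m\times n$ matrix modulo 2, and add up the resulting bits modulo 3. Its security has so far been an assumption of its own. We derive it from learning parity with noise (LPN).

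Our tool, which we call uniform key consensus (UKC), resembles the key consensus of Jin and Zhao. It turns a block of noisy equations into one noiseless example of a prescribed function. We bound the number of errors that a UKC scheme can tolerate, and construct a scheme that meets the bound up to a constant factor. The results hold with any two distinct primes $p,q$ in place of $2,3$, assuming that LPN over $\F_p$ in dimension $\ell$ is hard for polynomial-size circuits.
\begin{itemize}
\item The function is a weak PRF for $m=n$ if LPN is hard at some noise rate $2^{-\omega(\sqrt{\log\ell})}$. In particular, any inverse-polynomial rate suffices.
\item If LPN is hard at rate $\ell^{-\beta}$, then for polynomially bounded $m$ the function is a weak PRF exactly when $m=\omega(\log n)$.
\item Under the same assumption, the variant with a public random compressing matrix is a weak PRF with $n^{c}$ output symbols, for every $c<\beta/(1+\beta)$.
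\end{itemize}
The security we prove is superpolynomial. The further conjecture of exponential security remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

Pseudorandom functions are increasingly evaluated inside other protocols, such as secure computation, oblivious PRFs and signatures built from zero-knowledge proofs. There the cost of a function depends mainly on how many nonlinear layers it has. Constructions with a reduction to a standard problem tend to be expensive in this measure, and the cheap constructions rest on cryptanalysis alone.

A prominent cheap construction is due to Boneh, Ishai, Passel\`egue, Sahai and Wu \cite{BIP18}. Its key is a uniformly random matrix $A\in\F_2^{m\times n}$, and
\[
F_A(x)=\sum_{i=1}^m \big((Ax)_i \bmod 2\big) \bmod 3 .
\]
This is one $\mathrm{MOD}_3$ gate on top of one layer of parities. They conjectured that it is a \emph{weak} PRF, meaning that its values on random inputs look random, and moreover that its security is exponential. They also considered other pairs of primes, and longer outputs obtained by replacing the sum with a public linear map. These \emph{alternating-moduli} functions have since been developed into protocols and signature schemes \cite{DGH21,APRR24}.

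The evidence for the conjecture has been resistance to particular attacks, and some related designs have been weakened by cryptanalysis \cite{CCKK21,HLR26}. Chen, Ji and Li \cite{CJL25} took up the lack of a reduction. They introduced a related problem, learning with alternating moduli, and based it on learning with errors (LWE) for certain large moduli. They left constant moduli without a reduction. In the other direction, Ding, Jain and Komargodski \cite{DJK25} built a different weak PRF, of logarithmic depth, from LPN with inverse-polynomial noise. To our knowledge, no reduction from a standard assumption was known for $F_A$ itself.

The difficulty is that LPN samples have errors and the examples of $F_A$ have none. Flipping any single bit of $Ax$ changes $F_A(x)$, so there is no rounding step in which an error could disappear.

\subsection{Our Contributions}

Our method has an analogue in key exchange. Jin and Zhao \cite{JZ16} isolated the step in which two parties holding close values $\sigma_1,\sigma_2$ agree on an exact key, and called it key consensus. One party sends a hint. If the values are close, the hint lets the other party recover the key. If $\sigma_1$ is uniform, the hint is independent of the key.

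A similar step occurs inside our reduction. The reduction holds a noisy vector $\sigma_1=Xs+e$. The PRF, which knows $s$, plays the party holding $\sigma_2=Xs$. The hint is placed in the PRF's input, and the consensus key becomes the label of that input. This imposes two new requirements. Reconciliation must be done by the prescribed function, such as the sum of bits modulo 3, and the argument of that function must be uniformly distributed. We call such a scheme \emph{uniform key consensus}.

We construct UKC from the incidence matrix of points and hyperplanes in a projective space over $\F_q$. Modulo $p$ this matrix is invertible, so we can mix LPN samples with it and keep their coefficient vectors uniform. Over $\F_q$, the effect of a few errors lies in a small space of low-degree polynomials. We can therefore cancel all such errors at once with few constraints, too few to bias the argument of the function. This gives the following results.

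\begin{itemize}
\item The function of \cite{BIP18}, with its original key and input distributions, is a weak PRF under LPN with noise rate $2^{-\omega(\sqrt{\log \ell})}$ (Theorem~\ref{th:one}). This assumption is implied by LPN at any inverse-polynomial rate, including the rate $\ell^{-1/2}$ used for public-key encryption \cite{Ale03}.
\item At an inverse-polynomial rate, $m=\omega(\log n)$ rows are necessary and sufficient (Theorem~\ref{th:rows}).
\item At such a rate, the variant with a public random matrix is secure with polynomially many outputs (Theorem~\ref{th:many}).
\end{itemize}

We also prove that UKC for the mod-2/mod-3 function tolerates only logarithmically many errors (Theorem~\ref{th:bound}). Our scheme is optimal in this respect up to a constant factor.

\subsection{Related and Concurrent Works}

The closest work in technique is that of Qian \cite{Qia26}, who obtains pseudorandomness in $\mathrm{TC}^0$ from LWE. His reduction applies a random affine map to a block of samples. The map carries Gaussian errors to the uniform distribution on a fiber of a rounding map, while the public matrix stays uniform. Our reduction follows the same general plan. Here the errors are sparse, the moduli are constant, and the function is fixed in advance, and the construction in Section~\ref{sec:con} is specific to this setting.

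Other low-depth PRFs related to LPN include the depth-two weak PRF of \cite{BCG20}, which assumes a variable-density variant of LPN, and the logarithmic-depth strong PRFs of \cite{DJK26}. Neither addresses the security of $F_A$.

Several of our ingredients are classical. Masking a chosen value with a noisy secret is the code-offset construction of fuzzy extractors \cite{DORS08}. Randomizing a linear secret by an invertible matrix is a standard self-reduction. Lemma~\ref{le:rank} is well known in design theory \cite{Ham73}, and Proposition~\ref{pr:sparse} is a standard argument from sparse interpolation \cite{CDGK91}. We prove both for completeness.

\section{Preliminaries}

Throughout, $p\ne q$ are fixed primes and $\zeta=\exp(2\pi i/q)$. Implied constants may depend on $p$ and $q$, and $\log$ has base 2. We write $\wt(e)$ for the number of nonzero entries of $e$, and $x\gets S$ for a uniform choice from a set $S$. Two distributions are \emph{$\delta$-close} if their statistical distance is at most $\delta$. Adversaries are non-uniform circuits.

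We use the minimum distance of Reed--Muller codes.

\begin{fact}[\cite{KLP68}]\label{fa:rm}
Let $0\le h\le d+1$ be an integer. If a nonzero function $\F_q^{d+1}\to\F_q$ is given by a polynomial of total degree at most $h(q-1)$, then it is nonzero on at least $q^{d+1-h}$ points.
\end{fact}

For $a\neq a'$ in $\F_q$ we have $|\zeta^a+\zeta^{a'}|\le 2\cos(\pi/q)$. Since $1-\cos x\ge 2x^2/\pi^2$ on $[0,\pi]$, it follows that
\begin{equation}\label{eq:cos}
\tfrac12\,|\zeta^a+\zeta^{a'}|\le 1-2/q^2 .
\end{equation}

\subsection{The LPN Problem and Alternating-Moduli Functions}

An LPN sample \cite{BFKL93} with secret $s\in\F_p^\ell$ and noise rate $\rho$ is a pair $(a,\langle a,s\rangle+e)$. Here $a\gets\F_p^\ell$, and the error $e$ is $0$ with probability $1-\rho$ and otherwise uniform in $\F_p\setminus\{0\}$. We say that \emph{LPN is hard at rate $\rho=\rho(\ell)$} if, for $s\gets\F_p^\ell$, every polynomial-size circuit family has negligible advantage in distinguishing polynomially many independent samples from uniform pairs. Noise can always be added, so hardness at one rate implies hardness at every larger rate up to $1-1/p$.

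Fix a nonconstant map $\varphi:\F_p\to\F_q$, and apply it to vectors entry by entry. For a secret $A\in\F_p^{m\times n}$ and a public $B\in\F_q^{t\times m}$, define
\[
F_{A,B}(x)=B\,\varphi(Ax)\in\F_q^t,\qquad x\in\F_p^n .
\]
We write $F_A$ when $t=1$ and $B$ is the all-ones row. In \cite{BIP18}, $\varphi$ reduces the representative in $\{0,\dots,p-1\}$ modulo $q$.

An adversary is given $B$ and $N$ examples with independent uniform inputs $x_j$. Its \emph{advantage} is the gap between its acceptance probabilities on $(x_j,F_{A,B}(x_j))_{j\le N}$, where $A\gets\F_p^{m\times n}$, and on examples with independent uniform labels. The family is a \emph{weak PRF} if every adversary of size $\poly(n)$ has negligible advantage.

Let $B_i$ denote the $i$-th column of $B$. Call $B$ \emph{$k$-good} if, for every nonzero $\eta\in\F_q^t$, at least $k/4$ of the values $\langle\eta,B_1\rangle,\dots,\langle\eta,B_k\rangle$ are nonzero. The all-ones row is $k$-good for all $k\le m$. By Hoeffding's inequality and a union bound, a uniform $B$ fails to be $k$-good with probability at most $q^t\exp(-k/8)$.

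\section{Uniform Key Consensus with Noise}

In this section $B$ and $k\le m$ are fixed, and
\[
g(y)=\sum_{i=1}^k B_i\,\varphi(y_i)\in\F_q^t,\qquad y\in\F_p^k .
\]

\begin{definition}\label{def:ukc}
A \emph{uniform key consensus} scheme for $g$, with length $K$, radius $w$ and error $\delta$, is given by a distribution $\mathcal S$ on pairs $(y,M)$, where $y\in\F_p^k$ and $M\in\F_p^{k\times K}$ has rank $k$. It consists of two procedures.
\begin{itemize}
\item $\Con(\sigma_1)$, on input $\sigma_1\in\F_p^K$, draws $(y,M)$ from $\mathcal S$. It outputs the key $\kappa=g(y)$, the matrix $M$, and the hint $v=y+M\sigma_1$.
\item $\Rec(\sigma_2,M,v)$, on input $\sigma_2\in\F_p^K$, outputs $g(v-M\sigma_2)$.
\end{itemize}
We require three properties.
\begin{description}
\item[Correctness:] If $\wt(\sigma_1-\sigma_2)\le w$, then $\Rec$ always outputs $\kappa$.
\item[Uniformity:] For all fixed $\sigma_1,\sigma_2$ with $\wt(\sigma_1-\sigma_2)\le w$, the vector $v-M\sigma_2$ is $\delta$-close to uniform on $\F_p^k$.
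\item[Security:] If $\sigma_1\gets\F_p^K$, then $v$ is uniform and independent of $(\kappa,M)$, and $\kappa$ is $2\delta$-close to uniform.
\end{description}
\end{definition}

Correctness and security are modelled on \cite{JZ16}. In the asymmetric scheme of that paper, the reconciling party rounds a value that lies near an encoding of the key, and such a value is far from uniform. Uniformity is therefore the new requirement. The matrix $M$ may be correlated with $\kappa$, because our reduction never reveals it. We also do not require $\mathcal S$ to be efficiently samplable.

\subsection{Efficiency Upper Bound of UKC}

\begin{theorem}\label{th:bound}
Let $p=2$, and let $B$ be the all-ones row. Every UKC scheme for $g$ has radius $w<\log(k+1)$.
\end{theorem}

\noindent\textsf{Remark:} The proof exhibits an error of weight at most $\log(k+1)$ that changes the key. Suppose that $k$ and $1/\rho$ are polynomial in $n$ and that $K\rho\le1$. Then this error occurs with probability at least $n^{-O(\log n)}$, which limits our reduction to quasi-polynomial security. It is not an attack on $F_A$.

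\begin{proposition}\label{pr:sparse}
Let $q$ be odd. Let $h:\F_2^K\to\F_q$ be a linear combination, with nonzero coefficients, of $s\ge1$ distinct characters $e\mapsto(-1)^{\langle\mu,e\rangle}$. Then $h(e)\ne0$ for some $e$ with $\wt(e)\le\log s$.
\end{proposition}

\begin{proof}
For $s=1$ take $e=0$. Otherwise choose a coordinate $j$ on which the vectors $\mu$ do not all agree. Write $h=h_0+(-1)^{e_j}h_1$, where $h_0$ and $h_1$ do not depend on $e_j$. Both have at least one term, and one of them has at most $s/2$ terms. By induction it is nonzero at some $e$ with $e_j=0$ and $\wt(e)\le\log s-1$. The values of $h$ at $e$, and at $e$ with coordinate $j$ flipped, are $h_0(e)\pm h_1(e)$. Since $q$ is odd, they are not both zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bound}]
Fix $(y,M)$ in the support of $\mathcal S$. As $q$ is odd, $\varphi(a)=c_0+c_1(-1)^a$ with $c_1\neq0$. The rows of $M$ are distinct and nonzero. Hence $g(y+Me)-g(y)$, as a function of $e$, is a combination of $k$ or $k+1$ distinct characters with nonzero coefficients. By Proposition~\ref{pr:sparse} it is nonzero at some $e$ of weight at most $\log(k+1)$. Correctness forces $\wt(e)>w$.
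\end{proof}

\subsection{Construction and Analysis of Projective UKC}\label{sec:con}

Fix an integer $w\ge1$, and let $d$ be the least integer with $q^{d-2w}\ge4k$. Let $\cP$ contain one nonzero vector from each line through the origin of $\F_q^{d+1}$. We call its elements \emph{points}. Put
\[
K=|\cP|=\frac{q^{d+1}-1}{q-1},\qquad D=p\binom{d+1+w(q-1)}{w(q-1)} .
\]
Then
\begin{equation}\label{eq:sizes}
4k\le q^d\le K<2q^d<8kq^{2w+1},\qquad D\le p\,(d+2)^{w(q-1)} .
\end{equation}

We index the coordinates of $\F_p^K$ by $\cP$. For $u\in\F_q^{d+1}$, let $h_u\in\F_p^K$ have entry $1$ at $c\in\cP$ if $\langle u,c\rangle\ne0$, and entry $0$ otherwise. Note that $h_0=0$, and that $h_u$ is unchanged when $u$ is multiplied by a nonzero scalar. A function of $u$ with this last property is called \emph{scale-invariant}.

An error $e\in\F_p^K$ will add $\langle h_u,e\rangle\in\F_p$ to a coordinate that has been assigned the point $u$. Its effect on $\varphi$ is the function
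\[
f_e(a,u)=\varphi\big(a+\langle h_u,e\rangle\big)-\varphi(a)\in\F_q,\qquad a\in\F_p,\ u\in\F_q^{d+1}.
\]
Let $\cF$ be the $\F_q$-linear span of the functions $f_e$ with $\wt(e)\le w$.

Let $\mathcal U$ be the set of tuples $\mathbf u=(u_1,\dots,u_k)$ of distinct points, and let $M_{\mathbf u}$ be the matrix with rows $h_{u_1},\dots,h_{u_k}$. Call a pair $(y,\mathbf u)\in\F_p^k\times\mathcal U$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\sum_{i=1}^k B_i\,f(y_i,u_i)=0\qquad\text{for every } f\in\cF .
\end{equation}
The scheme is given in Algorithm~\ref{alg:ukc}.

\begin{algorithm}[H]
\caption{Projective UKC}\label{alg:ukc}
\begin{algorithmic}[1]
\Procedure{$\Con$}{$\sigma_1$}
\State choose $(y,\mathbf u)$ uniformly among the admissible pairs
\State \Return $(\kappa,M,v)=\big(g(y),\ M_{\mathbf u},\ y+M_{\mathbf u}\sigma_1\big)$
\EndProcedure
\Procedure{$\Rec$}{$\sigma_2,M,v$}
\State \Return $g(v-M\sigma_2)$
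\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{th:ukc}
Let $B$ be $k$-good, let $\lambda\ge1$, and suppose that
\begin{equation}\label{eq:cond}
k\ \ge\ 8p\,q^{2w+2}\,(tD\ln q+\lambda).
\end{equation}
Then admissible pairs exist, and Algorithm~\ref{alg:ukc} is a UKC scheme for $g$ with length $K$, radius $w$ and error $\delta=2^{-\lambda}$.
\end{theorem}

We first record one property of the vectors $h_u$ in each characteristic.

\begin{lemma}\label{le:rank}
The vectors $h_u$, $u\in\cP$, are linearly independent over $\F_p$. In particular, every $M_{\mathbf u}$ has rank $k$.
\end{lemma}

\begin{proof}
Let $H$ be the $K\times K$ integer matrix with these $0/1$ rows. A nonzero linear form is nonzero at $q^d$ points. Two independent forms are both nonzero at $(q-1)q^{d-1}$ points. So $HH^T=q^{d-1}\big(I+(q-1)J\big)$, where $J$ is the all-ones matrix. Its eigenvalues are $q^{d-1}$ and $q^{d-1}(1+(q-1)K)=q^{2d}$. Thus $\det(H)^2$ is a power of $q$, and $\det H$ is nonzero modulo $p$.
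\end{proof}

\begin{lemma}\label{le:deg}
If $\wt(e)\le w$, then every $\F_q$-valued function of $\langle h_u,e\rangle$ is a scale-invariant polynomial in $u$ of degree at most $w(q-1)$. For all $f\in\cF$ and $a\in\F_p$, the function $f(a,\cdot)$ is such a polynomial and satisfies $f(a,0)=0$. Consequently $\dim\cF\le D$.
\end{lemma}

\begin{proof}
The value $\langle h_u,e\rangle$ is determined by the at most $w$ linear forms $\langle u,c\rangle$ with $e_c\ne0$. Every function of $w$ elements of $\F_q$ is a polynomial of degree at most $w(q-1)$ in them. This proves the first claim. The second holds for each $f_e$, since $h_0=0$, and extends by linearity. Finally, there are $p$ choices of $a$ and $D/p$ monomials of degree at most $w(q-1)$ in $d+1$ variables.
\end{proof}

\subsubsection{Correctness, Uniformity and Security}

The main step is to show that conditioning on \eqref{eq:adm} leaves the noisy vector $y+M_{\mathbf u}e$ almost uniform.

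\begin{lemma}\label{le:unif}
Under the hypotheses of Theorem~\ref{th:ukc}, admissible pairs exist. For every $e$ with $\wt(e)\le w$, if $(y,\mathbf u)$ is a uniform admissible pair, then $y+M_{\mathbf u}e$ is $\delta$-close to uniform.
\end{lemma}

\begin{proof}
Fix $e$. For $z\in\F_p^k$ put
\[
R(z)=|\cF|^t\cdot\Pr_{\mathbf u\gets\mathcal U}\big[(z-M_{\mathbf u}e,\ \mathbf u)\text{ is admissible}\big].
\]
We will show that $\E_z|R(z)-1|\le\delta$ for uniform $z$.

\medskip\noindent\emph{Step 1: Fourier expansion.}
For $\xi=(\xi_1,\dots,\xi_t)\in\cF^t$ and $i\le k$, define
\[
f_i^\xi=\sum_{j=1}^t B_{ji}\,\xi_j\in\cF,\qquad \psi_i^\xi(a,u)=f_i^\xi\big(a-\langle h_u,e\rangle,\ u\big).
\]
For a fixed pair $(y,\mathbf u)$, the map $\xi\mapsto\sum_i f_i^\xi(y_i,u_i)$ is a linear functional on $\cF^t$. It is zero exactly when the pair is admissible. Orthogonality of characters gives
\begin{equation}\label{eq:fourier}
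R(z)=1+\sum_{\xi\ne0}\ \E_{\mathbf u\gets\mathcal U}\ \prod_{i=1}^k\zeta^{\psi_i^\xi(z_i,u_i)} .
\end{equation}
Fix $\xi\neq0$ for the next two steps, and drop it from the notation.

\medskip\noindent\emph{Step 2: many factors are far from constant.}
Choose $(a^\circ,u^\circ)$ at which $(\xi_1,\dots,\xi_t)$ takes a nonzero value. Since $B$ is $k$-good, $f_i(a^\circ,u^\circ)\ne0$ for at least $k/4$ indices $i$. Call these indices \emph{active}, and put $a^*=a^\circ+\langle h_{u^\circ},e\rangle$.

For active $i$, the function $\psi_i(a^*,\cdot)$ is nonzero at $u^\circ$ and zero at $0$, so it is not constant. Moreover
\[
\psi_i(a^*,u)=\sum_{b\in\F_p}\mathbf 1\big[\langle h_u,e\rangle=b\big]\cdot f_i(a^*-b,u),
\]
so by Lemma~\ref{le:deg} it is scale-invariant and has degree at most $2w(q-1)$. For any $c\in\F_q$, apply Fact~\ref{fa:rm} to $\psi_i(a^*,\cdot)-c$, discard the zero vector, and pass to points. We obtain
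\begin{equation}\label{eq:many}
\big|\{u\in\cP:\psi_i(a^*,u)\ne c\}\big|\ \ge\ \frac{q^{d+1-2w}-1}{q-1}\ \ge\ q^{d-2w}.
\end{equation}

\medskip\noindent\emph{Step 3: bounding one term.}
Sample $\mathbf u$ as follows. Draw $2k$ distinct points $u_1^0,u_1^1,\dots,u_k^0,u_k^1$ one after another, each uniformly among the unused points. Then let $u_i$ be $u_i^0$ or $u_i^1$ according to independent fair coins. By symmetry, $\mathbf u$ is uniform on $\mathcal U$. Averaging over the coins first gives
\[
\E_z\Big|\E_{\mathbf u}\prod_i\zeta^{\psi_i(z_i,u_i)}\Big|\le\E\prod_{i=1}^k\Lambda_i,
\qquad
\Lambda_i=\tfrac12\Big|\zeta^{\psi_i(z_i,u_i^0)}+\zeta^{\psi_i(z_i,u_i^1)}\Big|\le1 .
\]
Reveal the triples $(z_i,u_i^0,u_i^1)$ in order. Let $i$ be active, and condition on the earlier triples. With probability $1/p$ we have $z_i=a^*$. Given this and $u_i^0$, inequality \eqref{eq:many} shows that at least $q^{d-2w}-2k\ge q^{d-2w}/2$ unused points give $\psi_i(a^*,\cdot)$ a value different from $\psi_i(a^*,u_i^0)$. As $K<2q^d$, the point $u_i^1$ is one of them with probability at least $q^{-2w}/4$. By \eqref{eq:cos}, the conditional expectation of $\Lambda_i$ is at most
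\[
1-\frac1p\cdot\frac{q^{-2w}}4\cdot\frac2{q^2}=1-\frac1{2p\,q^{2w+2}} .
\]
There are at least $k/4$ active indices, so $\E\prod_i\Lambda_i\le\exp\big(-k/(8p\,q^{2w+2})\big)$.

\medskip\noindent\emph{Step 4: conclusion.}
The sum in \eqref{eq:fourier} has fewer than $q^{tD}$ terms. By \eqref{eq:cond},
\[
\E_z|R(z)-1|\le q^{tD}\exp\Big(-\frac{k}{8p\,q^{2w+2}}\Big)\le\exp(-\lambda)\le\delta .
\]
Hence $\bar R=\E_zR(z)$ satisfies $|\bar R-1|\le\delta<1$, and admissible pairs exist. The map $(y,\mathbf u)\mapsto(y+M_{\mathbf u}e,\mathbf u)$ is a bijection of $\F_p^k\times\mathcal U$. So $y+M_{\mathbf u}e$ has density $R/\bar R$ with respect to the uniform distribution. Finally,
\[
\E_z\big|R(z)/\bar R-1\big|\le|1-\bar R|+\E_z|R(z)-1|\le2\delta . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ukc}]
The rank condition is Lemma~\ref{le:rank}. Let $e=\sigma_1-\sigma_2$ have weight at most $w$. Then $v-M\sigma_2=y+M_{\mathbf u}e$, so uniformity is Lemma~\ref{le:unif}. Correctness follows from \eqref{eq:adm}, since
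\[
g(y+M_{\mathbf u}e)-g(y)=\sum_{i=1}^kB_i\,f_e(y_i,u_i)=0 .
\]

For security, let $\sigma_1$ be uniform. Since $M$ has rank $k$, the hint $y+M\sigma_1$ is uniform conditioned on any $(y,M)$. It remains to consider $\kappa=g(y)$. By Lemma~\ref{le:unif} with $e=0$, it is $\delta$-close to $g(z)$ for uniform $z$. As $\varphi$ takes two different values, \eqref{eq:cos} gives $|\E_{a\gets\F_p}\zeta^{c\varphi(a)}|\le1-4/(pq^2)$ for every $c\ne0$. Since $B$ is $k$-good, every nonzero $\eta\in\F_q^t$ satisfies
\[
\big|\E_z\zeta^{\langle\eta,g(z)\rangle}\big|\le\exp\big(-k/(pq^2)\big).
\]
By Fourier inversion, the distance of $g(z)$ from uniform is at most $q^t\exp(-k/(pq^2))$. This is at most $\delta$ by \eqref{eq:cond}.
\end{proof}

\section{LPN-Based Weak PRFs from UKC}

We now use UKC as a black box. The reduction hides the LPN secret in the first $k$ rows of $A$, and chooses the other rows itself.

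\subsection{Security Proof}

\begin{theorem}\label{th:red}
Let $m\ge k$ and $n\ge k(\ell+1)$. Suppose that $g$ has a UKC scheme with length $K$, radius $w$ and error $\delta$. For every adversary $\mathcal A$ of size $S$ against $F_{A,B}$ that uses $N$ examples, there is a distinguisher $\mathcal D$ of size $S+N\cdot\poly(m,n,t,K)$ for LPN with dimension $\ell$, rate $\rho$ and $NK$ samples such that
\[
\Adv(\mathcal A)\le\Adv(\mathcal D)+N\big(3\delta+(K\rho)^{w+1}\big)+p^{k-n}.
\]
\end{theorem}

\begin{proof}
Let $A'$ consist of the last $m-k$ rows of $A$, and $B'$ of the last $m-k$ columns of $B$. The matrix $A'$ is uniform in every game where it is used.

Identify $\tilde x\in\F_p^n$ with a triple $(Z,v,x')$, where $Z\in\F_p^{k\times\ell}$, $v\in\F_p^k$ and $x'\in\F_p^{n-k(\ell+1)}$. For $s\in\F_p^\ell$, let $A_s$ be the $k\times n$ matrix of the linear map
\[
(Z,v,x')\mapsto v-Zs .
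\]
This map is onto, so $A_s$ has rank $k$. Consider the following games, and let $P_j$ be the probability that $\mathcal A$ accepts in $G_j$.

\begin{description}
\item[Game $G_0$.] The examples are $(x,F_{A,B}(x))$ with a uniform key $A$.

\item[Game $G_1$.] Draw $s\gets\F_p^\ell$ and $T\gets\mathrm{GL}_n(\F_p)$. For each example, draw $(Z,v,x')$ uniformly and output
\[
x=T^{-1}(Z,v,x')\qquad\text{with label}\qquad g(v-Zs)+B'\varphi(A'x).
\]

\item[Game $G_2$.] Draw $s$ and $T$ as before. For each example, take $K$ fresh LPN samples with secret $s$, written as $X\in\F_p^{K\times\ell}$ and $b=Xs+e$. Run $(\kappa,M,v)\gets\Con(b)$, draw $x'$ uniformly, and output
\[
x=T^{-1}(MX,v,x')\qquad\text{with label}\qquad\kappa+B'\varphi(A'x).
\]

\item[Game $G_3$.] This is $G_2$ with each $b$ replaced by an independent uniform vector.

\item[Game $G_4$.] The inputs and labels are independent and uniform.
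\end{description}

\begin{lemma}
$|P_0-P_1|\le p^{k-n}$.
\end{lemma}
\begin{proof}
In $G_1$ the inputs are uniform and independent of $(s,T,A')$. The labels are those of the key whose first $k$ rows are $A_sT$. This matrix is uniform among the $k\times n$ matrices of rank $k$. A uniform $k\times n$ matrix has smaller rank with probability at most $\sum_{i<k}p^{i-n}\le p^{k-n}$.
\end{proof}

\begin{lemma}
$|P_1-P_2|\le N\big(\delta+(K\rho)^{w+1}\big)$.
\end{lemma}
\begin{proof}
Fix $(s,T,A')$. In both games the examples are then independent, so it suffices to compare one of them.

In $G_2$, put $Z=MX$ and $z=v-Zs=y+Me$. The matrix $X$ is uniform and independent of $(y,M,e)$, and $M$ has rank $k$. Hence $Z$ is uniform and independent of $(z,\kappa)$. The example is a fixed function of $(Z,z,\kappa,x')$, because $v=z+Zs$. The example in $G_1$ is the same function of $(Z,z,g(z),x')$, with $Z$, $z$ and $x'$ independent and uniform.

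For each $e$ of weight at most $w$, correctness gives $\kappa=g(z)$, and uniformity says that $z$ is $\delta$-close to uniform. Finally, $\Pr[\wt(e)>w]\le\binom K{w+1}\rho^{w+1}\le(K\rho)^{w+1}$.
\end{proof}

\begin{lemma}
$|P_2-P_3|\le\Adv(\mathcal D)$ for some $\mathcal D$ of the stated size.
\end{lemma}
\begin{proof}
Both games apply the same procedure to the blocks $(X,b)$, and this procedure does not use $s$. Its other random choices are $T$, $A'$, the vectors $x'$, and the $N$ pairs $(y,M)$ drawn by $\Con$. All of them are independent of the challenge. By averaging, we can fix them without decreasing the gap between the two acceptance probabilities. Let $\mathcal D$ have these values built in. It then only multiplies matrices, evaluates $\varphi$, and runs $\mathcal A$.
\end{proof}

\begin{lemma}
$|P_3-P_4|\le2N\delta$.
\end{lemma}
\begin{proof}
Fix $(T,A')$. In $G_3$, the pair $(MX,\,y+Mb)$ is uniform conditioned on any $(y,M)$. So $x$ is uniform and independent of $\kappa$. By the security of UKC, $\kappa$ is $2\delta$-close to uniform. Hence each example is $2\delta$-close to a uniform pair, and the examples are independent.
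\end{proof}

Adding the four bounds proves Theorem~\ref{th:red}.
\end{proof}

\subsection{Parameter Selection}

We combine Theorems~\ref{th:ukc} and~\ref{th:red}, always with $\ell=\lfloor n/k\rfloor-1$. The parameters $(k,w,\lambda)$ belong to the analysis, and the function does not depend on them.

It is enough to find, for every constant $\gamma>0$ and all large $n$, parameters that satisfy \eqref{eq:cond} together with
\begin{equation}\label{eq:goal}
k\le m,\qquad k\le n^{1-\Omega(1)},\qquad K\le\poly(n),\qquad 2^{-\lambda}+(K\rho(\ell))^{w+1}=O(n^{-\gamma}).
\end{equation}
Indeed, then $\ell=n^{\Omega(1)}$. So a polynomial-size $\mathcal A$ yields a $\mathcal D$ of size $\poly(\ell)$, whose advantage is negligible in $n$. For $k$-good $B$, the advantage of $\mathcal A$ is therefore $O(Nn^{-\gamma})$ plus a negligible term. As $\gamma$ is arbitrary, it is negligible. Table~\ref{tab} lists our choices.

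\begin{table}[H]
\centering
\begin{tabular}{l|c|c|c|c|c}
\hline
& noise rate & outputs $t$ & radius $w$ & $\lambda$ & hidden rows $k$\\ \hline
Theorem~\ref{th:one} & $2^{-\omega(\sqrt{\log\ell})}$ & $1$ & $\Theta(\sqrt{\log n})$ & $w^2$ & $2^{\Theta(w)}$\\
Theorem~\ref{th:rows} & $\ell^{-\beta}$ & $1$ & $O(1)$ & $\Theta(\log n)$ & $\Theta(\log n)$\\
Theorem~\ref{th:many} & $\ell^{-\beta}$ & $\le n^c$ & $\lceil\sqrt{\log n}\,\rceil$ & $\log^2n$ & $\lceil tn^{\varepsilon}\rceil$\\ \hline
\end{tabular}
\caption{Parameters of the reduction.}\label{tab}
\end{table}

\begin{theorem}\label{th:one}
Assume that LPN over $\F_p$ is hard at some rate $\rho(\ell)=2^{-\omega(\sqrt{\log\ell})}$. If $n^{\Omega(1)}\le m\le\poly(n)$, then $F_A$ is a weak PRF.
\end{theorem}

\begin{proof}
Fix an integer constant $\Gamma$ with $q^{\Gamma-2}\ge2\big(3(\Gamma+q+4)\big)^{q-1}$. Take
\[
w=\big\lceil\sqrt{\gamma\log n}\,\big\rceil,\qquad\lambda=w^2,\qquad k=q^{\Gamma w}.
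\]
Then $d\le(\Gamma+2)w+2$, so $d+1+w(q-1)\le(\Gamma+q+4)w$. The bound $\binom ab\le(3a/b)^b$ gives
\[
D\le p\,\big(3(\Gamma+q+4)\big)^{w(q-1)}\le p\,2^{-w}\,k\,q^{-2w}.
\]
Thus $kq^{-2w}\ge2^wD/p$, and \eqref{eq:cond} holds once $2^w\ge8p^2q^2(\ln q+w^2)$. This is so for large $n$.

We have $k=n^{o(1)}$, and $K=2^{O(w)}$ by \eqref{eq:sizes}. Since $\ell=n^{1-o(1)}$, the noise rate is $2^{-\omega(w)}$, so $K\rho\le2^{-w}$ for large $n$. Both error terms in \eqref{eq:goal} are then at most $2^{-w^2}\le n^{-\gamma}$.
\end{proof}

These parameters give a scheme of radius $w=\Theta(\log k)$, which matches Theorem~\ref{th:bound} up to a constant factor.

\begin{theorem}\label{th:rows}
Assume that LPN over $\F_p$ is hard at rate $\ell^{-\beta}$ for some $\beta\in(0,1)$, and let $m\le\poly(n)$. Then $F_A$ is a weak PRF if and only if $m=\omega(\log n)$.
\end{theorem}

\begin{proof}
Let $m=\omega(\log n)$. Take $w=\lceil2\gamma/\beta\rceil$, $\lambda=\lceil\gamma\log n\rceil$ and $k=16p\,q^{2w+2}\lambda$. Then $k$ and $K$ are $O(\log n)$, and $d=O(\log\log n)$. By \eqref{eq:sizes}, $D=(\log\log n)^{O(1)}$. So $D\ln q\le\lambda$ for large $n$, which gives \eqref{eq:cond}. Also $k\le m$ and $K\rho\le n^{-\beta/2}$ for large $n$, and \eqref{eq:goal} follows.

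Conversely, suppose that $m\le C\log n$ for a constant $C$ and infinitely many $n$. For these $n$, the key has rank $m$ except with probability $p^{m-n}$. For all keys of rank $m$, the probability that $F_A(x)=0$ is the same multiple of $p^{-m}$. Since $q\nmid p^m$, it differs from $1/q$ by at least $1/(qp^m)=n^{-O(1)}$. One example therefore gives non-negligible advantage.
\end{proof}

\begin{theorem}\label{th:many}
Assume that LPN over $\F_p$ is hard at rate $\ell^{-\beta}$ for some $\beta\in(0,1)$. Let $t\le n^c$ for a constant $c<\beta/(1+\beta)$, and let $t\,n^{\Omega(1)}\le m\le\poly(n)$. Then $F_{A,B}$, with public $B\gets\F_q^{t\times m}$, is a weak PRF.
\end{theorem}

\begin{proof}
Choose a constant $\varepsilon>0$ so small that $(1+\beta)(c+\varepsilon)<\beta$ and $tn^\varepsilon\le m$ for large $n$. Take $w=\lceil\sqrt{\log n}\,\rceil$, $\lambda=\log^2n$ and $k=\lceil tn^\varepsilon\rceil$.

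Then $d=O(\log n)$. By \eqref{eq:sizes}, each of $q^{2w}$, $D$ and $K/k$ is $n^{o(1)}$. So \eqref{eq:cond} holds for large $n$. Moreover $\ell=\Omega(n^{1-c-\varepsilon})$, which gives
\[
K\rho\le n^{(c+\varepsilon)-\beta(1-c-\varepsilon)+o(1)}=n^{-\Omega(1)} .
\]
Since $w\to\infty$, we get \eqref{eq:goal} for every $\gamma$. The resulting bound holds for every $k$-good $B$. A uniform $B$ is $k$-good except with the negligible probability $q^t\exp(-k/8)$.
\end{proof}

For example, LPN at rate $\ell^{-1/2}$ gives a square key and $n^{0.33}$ output symbols.

\section{More Applications and Future Works}

Boneh et al.\ \cite{BIP18} observed that their conjecture implies hardness of learning for some very simple classes. These consequences now follow from LPN.

\begin{corollary}
Assume that binary LPN is hard at some rate $2^{-\omega(\sqrt{\log\ell})}$. Then no polynomial-time algorithm learns either of the following classes to error $1/4$ from noiseless uniform random examples, whatever form its hypothesis takes:
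\begin{itemize}
\item polynomials over $\F_3$ with $n$ monomials, as functions on $\{\pm1\}^n$;
\item permutation branching programs of width $3$ and length $O(n^2)$.
\end{itemize}
\end{corollary}

\begin{proof}
Take $(p,q)=(2,3)$ and $m=n$, and put $\chi_i=(-1)^{(Ax)_i}$. Then $\sum_i\chi_i=m+F_A(x)$ in $\F_3$, and each $\chi_i$ is a monomial in the variables $(-1)^{x_j}$.

A branching program with state $z\in\F_3$ can add $\chi_i$ to its state. It reads the variables in row $i$, negating $z$ for each that equals $1$. It then adds $1$ and reads the same variables again in the same way. The net effect is $z\mapsto\chi_i(\chi_iz+1)=z+\chi_i$. So a program of length $O(n^2)$ decides whether $F_A(x)=0$.

A learner for either class would predict this event on fresh inputs with error at most $1/4$. With uniform labels in $\F_3$, every predictor has error at least $1/3$. Testing the hypothesis on fresh examples would distinguish the two cases, contradicting Theorem~\ref{th:one}.
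\end{proof}

Our results are asymptotic, and they do not validate the concrete parameters used in implementations. They do not cover LPN with constant noise, output length $t=\Theta(m)$, the structured keys of \cite{DGH21,APRR24}, or the other candidates of \cite{BIP18}. The main remaining question is exponential, or even subexponential, security. By Theorem~\ref{th:bound}, an answer will need more than a better UKC scheme.

\end{document}
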